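# Collapse, Revival and the Logarithmic Density Peak of Attractive Bose Gases from the Many-Body Schrödinger Equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the far-from-equilibrium density of $N$ planar bosons with zero-range attraction near the collapse threshold, for $N\to\infty$. We use the exact Schrödinger equation, with no variational ansatz and no ultraviolet parameter. We prove that a gas released from a weak trap keeps the Townes shape for times of order $\sqrt N$, and that a bound cloud collapses and revives periodically. The amplitude is arbitrary, so energies above the particle emission threshold are included. The logarithmic density singularity predicted by Maki, Jiang and Zhou turns out to be the outer part of a universal square-root-of-logarithm profile. The constant that organizes their beat frequencies becomes an explicit function of the energy.

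## I. Introduction

When a symmetry is only approximate, the small terms that break it can decide the long-time motion. Scale invariance in cold atoms is a clean example. With $\hbar$ and the atomic mass equal to one, attractive bosons in the plane have the formal Hamiltonian

$$
H=-\frac12\sum_i\Delta_i-g\sum_{i<j}\delta^{(2)}(x_i-x_j), \tag{1.1}
$$

which is homogeneous under dilations [1]. In mean-field theory the Townes soliton is stationary at any size when $gN=a_*/2$, where $a_*\approx 11.70$. It collapses at larger coupling. Such solitons have been observed [2].

In the quantum theory the interaction must be renormalized, and $g$ is traded for the dimer binding energy $B_2$. This breaking of scale invariance is the quantum anomaly [3]. The $N$ particles then form a droplet with binding energy $B_N$. Frank and Seiringer [4] recently proved the prediction [5] that

$$
\lim_{N\to\infty}\frac1N\log\frac{B_N}{B_2}=b,\qquad b=\frac{8\pi}{a_*}. \tag{1.2}
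$$

The dynamics is less well understood. Maki, Jiang and Zhou [6], building on Ref. [7], reduced the gas to one size parameter $\lambda$ and quantized it as a particle of mass $m$ in a potential $-V/2\lambda^2$. They found a logarithmic singularity of the density at the center. They also found beats whose frequencies are related by powers of $e^{2\pi/\sqrt{mV}}$. Their model contains a free ultraviolet scale and treats the anomaly as negligible.

The closest later work is that of Petrov [8]. He included the anomaly through Bogoliubov theory and a Born–Oppenheimer approximation, obtained an equation of motion for $\lambda$, and computed its period. He noted that this description omits particle emission, which is allowed at large amplitude. The omission matters, since the loss of a single atom changes the potential for $\lambda$ at leading order, and a logarithmic peak requires large amplitude. Quenches have also been studied with a density-dependent coupling [9]. Rigorous work on the attractive gas concerns the mean-field time scale [10], on which a Townes soliton at rest does not change.

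In this article we prove that Petrov's equation governs the exact many-body density at every amplitude, on times $\sqrt N$ longer than the mean-field scale. We also prove that trapped ground states are admissible initial states. We then derive the density peak and the beat frequencies that replace those of Ref. [6]. To our knowledge, the dynamical theorem and the profile in Eq. (3.3) are new. The only many-body results we import are the construction of $H$ [11] and Eq. (1.2).

## II. Dynamics of Townes Packets

Let $Q$ be the positive radial solution of $\Delta Q-Q+Q^3=0$, so that $a_*=\int Q^2$. Define

$$
\sigma=\frac{Q^2}{a_*},\qquad \sigma_\lambda(x)=\frac{\sigma(x/\lambda)}{\lambda^2},\qquad m_2=\int |x|^2\sigma\approx1.187,\qquad \beta=\frac{a_*}{16\pi}. \tag{2.1}
$$

The standard identities for $Q$ give $\int|\nabla\sqrt\sigma|^2=1$ and $\int\sigma^2=2/a_*$.

From now on $H$ is the renormalized zero-range Hamiltonian [11], and $-B_N$ is the bottom of its spectrum. We measure lengths in units of $\sqrt{\beta/B_N}$, so that $B_N=\beta$ for every $N$. We write $X=(x_1,\dots,x_N)$ and $Y=|X|^2/N$. Expectation values are understood as quadratic forms, and probabilities refer to $|\Psi(X)|^2$.

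Let $H_\ell$ be the Hamiltonian with $B_2$ replaced by $e^\ell B_2$. By construction its form domain is independent of $\ell$, and its form is affine in $\ell$ [4, 11]. Together with dimensional analysis, this gives

$$
H_\ell=H-\ell\,\mathcal C\ \ge\ -\beta e^{\ell}, \tag{2.2}
$$

$$
\langle H_\ell\rangle_{\lambda^{-N}\Psi(\cdot/\lambda)}=\lambda^{-2}\langle H_{\ell+\log\lambda^2}\rangle_\Psi . \tag{2.3}
$$

Here $\mathcal C\ge0$ is the contact. Since $\mathcal C\le H_\ell+\beta e^{\ell+1}$, an upper bound on one $\langle H_\ell\rangle$ bounds $\langle\mathcal C\rangle$, and hence the energy at every other fixed $\ell$.

If $\langle H\rangle\to-\beta$, then Eq. (2.2) with small $\ell$ of either sign forces $\langle\mathcal C\rangle\to\beta$. After a dilation by $\lambda$, the energy $\langle H_\ell\rangle$ of such a state tends to

$$
U_\ell(\lambda)=-\beta\,\frac{1+\ell+\log\lambda^2}{\lambda^2},\qquad U\equiv U_0 . \tag{2.4}
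$$

Let $\mu_X=N^{-1}\sum_i\delta_{x_i}$, and let $W_2$ be the quadratic Wasserstein distance. We call a sequence of normalized bosonic states $\Psi_N$ a *Townes packet* with size $\lambda$ and velocity $\lambda'$ if

$$
\big\langle W_2^2(\mu_X,\sigma_\lambda)\big\rangle\to0,\qquad
\langle H\rangle_{\tilde\Psi_N}\to U(\lambda),\qquad
\tilde\Psi_N=e^{-i\lambda'|X|^2/(2\lambda\sqrt N)}\,\Psi_N . \tag{2.5}
$$

**Theorem 1.** *Let a Townes packet evolve under $H+\frac w2Y$, with $w\ge0$ fixed. At time $t=\sqrt N\tau$ it is a Townes packet whose size and velocity follow the solution of*

$$
m_2\frac{d^2\lambda}{d\tau^2}=-\frac{2\beta\log\lambda^2}{\lambda^3}-m_2w\lambda . \tag{2.6}
$$

*Uniformly on bounded intervals of $\tau$, the one-body density and the contact satisfy*

$$
\int\Big|\frac{\rho(x,\sqrt N\tau)}N-\sigma_{\lambda(\tau)}(x)\Big|\,d^2x\to0,\qquad
\langle\mathcal C\rangle\to\frac{\beta}{\lambda(\tau)^2}. \tag{2.7}
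$$

Equation (2.6) describes motion in the potential $U+\frac12m_2w\lambda^2$. This potential diverges at $\lambda=0$, so solutions remain positive for all times. For $w=0$ it is the equation proposed in Ref. [8].

**Theorem 2.** *Fix $\ell\in\mathbb R$ and $w_0>0$. The ground states of $H_\ell+\frac{w_0}2Y$, or any states within $o(1)$ of them in energy, form a Townes packet at rest. Its size is the unique root of*

$$
2\beta(\ell+\log\lambda_0^2)+m_2w_0\lambda_0^4=0 . \tag{2.8}
$$

One may therefore cool the gas in a trap of frequency $\sqrt{w_0/N}$, and then remove the trap and change the scattering length. Every initial size $\lambda_0>0$ can be reached this way. Theorem 1 is proved in Sec. IV and Theorem 2 in Appendix C.

## III. Density Profile and Beats of the Condensate

Set $w=0$ and release the gas from rest at $\lambda_0>1$. Its energy tends to $E=U(\lambda_0)<0$. With $s=1+\log\lambda^2$ and $s_+=1+\log\lambda_0^2$, energy conservation in Eq. (2.6) reads

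$$
\Big(\frac{d\lambda^2}{d\tau}\Big)^2=\frac{8\beta}{m_2}\,\Pi(s),\qquad \Pi(s)=s-s_+e^{s-s_+}. \tag{3.1}
$$

The zeros of $\Pi$ are $s_+$ and a point $s_-\in(0,1)$. However large $\lambda_0$ is, the gas contracts to a size between $e^{-1/2}$ and $1$, and then returns to $\lambda_0$.

By Theorem 1 the limiting density of a single packet is smooth at each instant. The singular profile appears in the average over one period,

$$
\bar\rho(r)=\frac N{\lambda_0^2}\,
\frac{\int_{s_-}^{s_+}\sigma(r/\lambda)\,\Pi^{-1/2}\,ds}{\int_{s_-}^{s_+}e^{s-s_+}\,\Pi^{-1/2}\,ds}. \tag{3.2}
$$

**Corollary.** *Let $s_r=1+\log\max(r^2,1)$. As $s_+-s_r\to\infty$,*

$$
\bar\rho(r)=\frac{N\sigma(0)}{\lambda_0^2}\,\sqrt{s_+}\,\big(\sqrt{s_+}-\sqrt{s_r}\big)\Big[1+O\big((s_+-s_r)^{-1/2}\big)\Big]. \tag{3.3}
$$

*Proof.* Assume $s_+\ge4$ and put $x=s_+-s$. On $[s_-,1]$ we have $\Pi'\ge1/2$, so the integral of $\Pi^{-1/2}$ there is bounded. On $[1,s_+]$, convexity gives $\log(s_+/s)\le x/2$, and hence $s(1-e^{-x/2})\le\Pi\le s$. Also,

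$$
\sigma(r/\lambda)=\sigma(0)\mathbf 1_{s>s_r}+O(e^{-|s-s_r|}).
$$

The numerator of Eq. (3.2) is therefore $2\sigma(0)(\sqrt{s_+}-\sqrt{s_r})+O(s_r^{-1/2})$.

In the denominator, write $\Pi=s_+(1-e^{-x})-x$ and use $x/(1-e^{-x})\le1+x$. The range $x>s_+/2$ is exponentially small, and the result is $2s_+^{-1/2}[1+O(1/s_+)]$. The relative error in Eq. (3.3) follows from $s_+/s_r\le1+s_+-s_r$. ∎

For $1\ll\log(\lambda_0/r)\ll\log\lambda_0$, Eq. (3.3) reduces to $N\sigma(0)\lambda_0^{-2}\log(\lambda_0/r)$. This is the logarithm found for $r\ll\lambda_0$ in Ref. [6], now with its coefficient. Further in, the density depends on $r$ through $\sqrt{\log r}$. It saturates for $r\lesssim1$ at about $2N\sigma(0)\lambda_0^{-2}\log\lambda_0$. This is twice the value obtained by extrapolating the logarithm to $r=1$.

The same profile appears without time averaging if $\lambda_0$ varies from shot to shot, with a probability density supported in a compact subset of $(1,\infty)$. The period is a nonconstant analytic function of $\lambda_0$. By the Riemann–Lebesgue lemma, every harmonic of the shot-averaged limiting density decays as $\tau\to\infty$. What remains is the average of Eq. (3.2) over $\lambda_0$.

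We turn to the beats. By Theorem 1, the frequencies in the limiting density are integer multiples of one frequency $\Omega(E)$. Put $L=\log(B_N/|E|)$ and substitute $\xi=e^{-L}\lambda^2$ in Eq. (3.1). This gives

$$
\Omega(E)=\frac{2\pi|E|}{\sqrt{m_2\beta N/2}\;J(L)},\qquad
J(L)=\int\frac{d\xi}{\sqrt{L+1+\log\xi-\xi}}, \tag{3.4}
$$

where the integral runs between the zeros of the radicand. As $L\to0$ we have $J\to\pi\sqrt2$, which gives Petrov's value $\Omega=3.80\,B_N/\sqrt N$ [8]. For large $L$, the denominator estimate above gives $J\sim2\sqrt L$, so

$$
\Omega(E)\simeq\frac{8.45\,|E|}{\sqrt{N\log(B_N/|E|)}}. \tag{3.5}
$$

For large $mV$, the $\nu$-th family of beats in Ref. [6] lies at $2\pi\nu|E|/\sqrt{mV}$. Equation (3.4) has the same form, with the constant $mV$ replaced by $\frac12m_2\beta NJ(L)^2$. A single scaling ratio therefore describes the beats only over energy windows in which $J$ changes little.

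## IV. Control of Fluctuations

We now prove Theorem 1. The kinetic and interaction energies are each of order $N$ in mean-field theory, while $U$ is of order one. We avoid computing this small remainder by using the exact bound (2.2). The argument is of modulated energy type [12].

Let $d(X)=W_2(\mu_X,\sigma)$. The triangle inequality gives $|\nabla d|\le N^{-1/2}$ and $|\sqrt Y-\sqrt{m_2}|\le d$. Define

$$
K_\ell=H_\ell+\beta(1+\ell)-\beta\ell\Big(\frac Y{m_2}-1\Big). \tag{4.1}
$$

**Proposition.** *For every $\ell_0$ there are $\Lambda>0$ and $\varepsilon_N\to0$ such that*

$$
\mathcal G_\ell:=K_\ell+\Lambda d^2+\varepsilon_N\ \ge\ 0\qquad\text{for }|\ell|\le\ell_0. \tag{4.2}
$$

The proof is in Appendix B. We use two consequences. First, $K_\ell$ is affine in $\ell$, with slope $\dot K=2\beta-\mathcal C-\beta Y/m_2$. For $|\ell|\le\ell_0-1$ this gives

$$
\pm\dot K=\mathcal G_\ell-\mathcal G_{\ell\mp1}\le\mathcal G_\ell . \tag{4.3}
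$$

Second, let $j_\Phi=\operatorname{Im}\bar\Phi\nabla\Phi$ be the current of a state $\Phi$. Removing the phase of $\Phi$ lowers its energy by exactly the flow energy, so

$$
\frac12\int\frac{|j_\Phi|^2}{|\Phi|^2}=\langle\mathcal G_\ell\rangle_\Phi-\langle\mathcal G_\ell\rangle_{|\Phi|}\le\langle\mathcal G_\ell\rangle_\Phi . \tag{4.4}
$$

*Proof of Theorem 1.* Let $\lambda(\tau)$ solve Eq. (2.6) and put $\ell(\tau)=\log\lambda^2$. Take $\ell_0=1+\max|\ell(\tau)|$ on the given time interval. Primes denote $\tau$ derivatives. The state in the co-moving frame is

$$
\Phi(X)=\lambda^Ne^{-i\lambda\lambda'|X|^2/(2\sqrt N)}\,\Psi(\lambda X,\sqrt N\tau).
$$

In the laboratory frame put $h=\langle H\rangle$, $c=\langle\mathcal C\rangle$, $y=\langle Y\rangle$ and $p=N^{-1/2}\int X\cdot j_\Psi$. The continuity equation, the anomalous virial identity [3] (see Appendix A) and energy conservation give

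$$
y'=2p,\qquad p'=2h+2c-wy,\qquad h'=-wp. \tag{4.5}
$$

By Eq. (2.3),

$$
\langle K_\ell\rangle_\Phi=\lambda^2h-\lambda\lambda'p+\tfrac12\lambda'^2y+\beta(1+2\ell)-\frac{\beta\ell\,y}{m_2\lambda^2}.
$$

Differentiate and insert Eqs. (2.6) and (4.5). The terms containing $h$, $p$, $w$ or $\ell y$ cancel, and we are left with

$$
\frac{d}{d\tau}\langle K_\ell\rangle_\Phi=\ell'\Big(2\beta-\lambda^2c-\frac{\beta y}{m_2\lambda^2}\Big)=\ell'\langle\dot K\rangle_\Phi . \tag{4.6}
$$

The continuity equation in the co-moving frame gives

$$
\Big|\frac d{d\tau}\langle d^2\rangle_\Phi\Big|
=\frac{\sqrt N}{\lambda^2}\Big|\int2d\,\nabla d\cdot j_\Phi\Big|
\le\frac1{\lambda^2}\Big(\langle d^2\rangle_\Phi+\int\frac{|j_\Phi|^2}{|\Phi|^2}\Big). \tag{4.7}
$$

The factor $\sqrt N$ from the long time scale has been cancelled by the Lipschitz constant of $d$.

Let $\mathcal F=\langle\mathcal G_\ell+d^2\rangle_\Phi$. Equations (4.3), (4.4), (4.6) and (4.7) give $|\mathcal F'|\le C\mathcal F$, with $C$ independent of $N$. By Eq. (2.5), $\mathcal F(0)\to0$. Gronwall's inequality then gives $\mathcal F(\tau)\to0$ uniformly.

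Hence $\langle d^2\rangle_\Phi\to0$, $\langle Y\rangle_\Phi\to m_2$ and $\langle H_\ell\rangle_\Phi\to-\beta(1+\ell)$. This is Eq. (2.5) at time $\tau$. Equation (4.3) gives $\langle\mathcal C\rangle_\Phi\to\beta$. Finally, $\rho/N$ converges weakly to $\sigma_\lambda$, and its gradient is bounded in $L^1$ by Lemma 3(i) below. It therefore converges in $L^1$. ∎

## V. Discussion

For large $N$ the anomaly alone stops the collapse and returns the gas to its initial size. This holds for any fixed number of cycles, even when the energy allows particle emission.

One discrete scaling survives. In units of $B_N$ the limiting motion does not depend on $N$. Adding one atom therefore maps the motion to itself, with all frequencies multiplied asymptotically by $B_{N+1}/B_N$. By Eq. (1.2), the geometric mean of these ratios tends to $e^b\approx8.567$. An experiment aimed at Eqs. (3.3) and (3.4) should accordingly resolve the atom number.

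The limit $N\to\infty$ is taken first, at fixed $\lambda_0$ and $\tau$, and we give no rate of convergence. In mean-field language, the coupling differs from its critical value by a relative amount $O(1/N)$, with an arbitrary constant. Deeper quenches are not covered. Resolving individual lines within a family of beats would require longer times. We also make no claim about the $t^{-2}$ scattering-state contribution of Ref. [6].

## Appendix A: Jastrow Form of the Zero-Range Hamiltonian

We use a ground state transformation with a Jastrow factor [13]. Fix a smooth radial probability density $\eta$ supported in $|x|\le1/2$. Put $\eta_R=R^{-2}\eta(\cdot/R)$ and $\zeta=\eta_R*\eta_R$. Define $f$ by

$$
f(r)=1\quad(r\ge R),\qquad f'(r)=-\frac g{2\pi r}\int_{|y|>r}\zeta(y)\,d^2y .
$$

The zero-range boundary condition is $\Psi\propto\log(a/r_{ij})$, where $r_{ij}=|x_i-x_j|$ and $a\propto B_2^{-1/2}$. The function $f$ satisfies it when $2\pi/g=\log(a/R)+c_\eta$, with $c_\eta$ depending only on $\eta$. This fixes $g>0$ for $R\ll a$, and we write $\gamma=gN$. For $r>0$ we have $\Delta f=g\zeta$. With $\kappa=\nabla f/f$,

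$$
|\kappa|\le\frac g{2\pi r}\mathbf 1_{r<R},\qquad 0\le\log f\le\frac g{2\pi}\log_+\frac Rr . \tag{A.1}
$$

Let $F=\prod_{i<j}f(r_{ij})$, $A=\nabla\log F$ and $D=\nabla-A$. Thus $A_i=\sum_j\kappa_{ij}$, where $\kappa_{ij}=\kappa(x_i-x_j)$. The quadratic form of $H$ is

$$
q[\Psi]=\frac12\|D\Psi\|^2-\int(V_2+V_3)|\Psi|^2, \tag{A.2}
$$

$$
V_2=\sum_{i<j}\frac{g\zeta}{f}(x_i-x_j),\qquad V_3=\frac12\sum_{i,j,k\ \rm distinct}\kappa_{ij}\cdot\kappa_{ik}.
$$

We justify this at the end of the appendix. Define the smoothed density $\rho_X=\eta_R*\mu_X$ and $Z=\int\rho_X^2=N^{-2}\sum_{i,j}\zeta(x_i-x_j)$. Since $f\ge1$,

$$
V_2\le\tfrac12\gamma NZ. \tag{A.3}
$$

Divide the plane into squares whose side is a small multiple of $R$. Their occupation numbers satisfy $\sum N_\square^2\le CN^2R^2Z$. If $n_i$ counts the particles within $4R$ of $x_i$, including $i$ itself, it follows that

$$
\sum_in_i\le CN^2R^2Z,\qquad \max_in_i\le CNR\sqrt Z. \tag{A.4}
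$$

The same bounds hold for any other fixed multiple of $R$.

For a vector field $G$ on configuration space, integration by parts gives

$$
\langle\operatorname{div}G\rangle=-2\operatorname{Re}\langle G\Psi,D\Psi\rangle-2\langle G\cdot A\rangle. \tag{A.5}
$$

The next lemma adapts the vector field proof of many-particle Hardy inequalities [14] to the weight $F^2$. For a triple of particles put

$$
s=r_{ij}+r_{jk}+r_{ki},\qquad \Sigma=r_{ij}^{-1}+r_{jk}^{-1}+r_{ki}^{-1}\ge\frac9s,\qquad \phi=\Big(\frac1s-\frac1{8R}\Big)_+ .
$$

If two sides $r,r'$ are at most $R$, then $s\le4\max(r,r')$ and $\phi\ge1/(2s)$. Hence

$$
\frac1{rr'}\le8\phi\Sigma. \tag{A.6}
$$

For normalized $\Psi$, not necessarily symmetric, write

$$
T=\frac{\|D\Psi\|^2}N,\quad \bar Z=\langle Z\rangle,\quad P=\sum_{i\ne j}\Big\langle\frac{\mathbf 1_{r_{ij}<2R}}{r_{ij}}\Big\rangle,\quad S_i=\sum_{j,k}\langle(\phi\Sigma)_{ijk}\rangle,
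$$

where $i,j,k$ are distinct in the last sum.

**Lemma 1.** *There are absolute constants $c_0,C>0$ with the following property. Suppose $\gamma\le a_*$, all $n_i\le\epsilon N$ on the support of $\Psi$, and $\gamma\epsilon\le c_0$. Then*

$$
P\le CN^2R\,(T+\bar Z),\qquad S_i\le C\epsilon N^2\Big(T+\bar Z+\frac{\langle n_i\rangle}{NR^2}\Big). \tag{A.7}
$$

*In particular, $\sum_iS_i\le C\epsilon N^3(T+\bar Z)$ and $\langle|V_3|\rangle\le C\gamma^2\epsilon N(T+\bar Z)$.*

*Proof.* First take $G_i=\sum_j(1-r_{ij}/2R)_+(x_i-x_j)/r_{ij}$. Then $|G_i|\le n_i$ and $\operatorname{div}G=\sum_{i\ne j}(r_{ij}^{-1}-R^{-1})\mathbf 1_{r_{ij}<2R}$. Equation (A.5) gives

$$
P\le\frac1R\sum_i\langle n_i\rangle+2\Big(NT\sum_i\langle n_i^2\rangle\Big)^{1/2}+\frac{\gamma\epsilon}\pi P .
$$

Absorb the last term, and use $n_i^2\le Nn_i$ and Eq. (A.4). This proves the bound on $P$.

Next fix a triple. Take $G_j=\phi\nabla_js$ and $G_k=\phi\nabla_ks$, with all other components zero. Since $|\nabla_js|\le2$ and $\Delta_js=r_{ij}^{-1}+r_{jk}^{-1}$, we have $|G|^2\le\phi\Sigma$ and

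$$
\operatorname{div}G\ \ge\ \phi\Sigma-\frac{8}{s^2}\mathbf 1_{s<8R}\ \ge\ \frac{\phi\Sigma}{18}-\frac{\mathbf 1_{s<8R}}{R^2}.
$$

Equation (A.5) and the Cauchy–Schwarz inequality give

$$
\langle\phi\Sigma\rangle\le C\int_{s<8R}\big(R^{-2}|\Psi|^2+|D_j\Psi|^2+|D_k\Psi|^2\big)+C\big\langle\phi(|A_j|+|A_k|)\big\rangle .
$$

Now sum over $j$ and $k$. All three sides are below $4R$ when $s<8R$, so the integral contributes at most $C\epsilon N(R^{-2}\langle n_i\rangle+NT)$.

It remains to bound the sum of $\phi|\kappa_{jl}|$ over $j,k,l$. The terms with $l\in\{i,k\}$ give at most $CgS_i\le C\gamma\epsilon S_i$. For the others, use $\phi\le\mathbf 1_{r_{ik}<4R}/(2r_{ij})$ and sum over $k$. This leaves

$$
C\gamma\epsilon\sum_{j,l}\Big\langle\frac{\mathbf 1_{r_{jl}<R}}{r_{ij}r_{jl}}\Big\rangle\le C\gamma\epsilon\Big(S_i+\frac PR\Big).
$$

Here Eq. (A.6) handles $r_{ij}\le R$, and $P/R$ handles $r_{ij}>R$. Absorbing the $S_i$ terms proves Eq. (A.7). The last two claims follow from Eqs. (A.4) and (A.6). ∎

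*Justification of Eq. (A.2).* In the construction of Refs. [4, 11], a state is an $H^1$ function plus the potential of charges on the collision planes. Smooth charges are dense, and functions vanishing near finitely many planes of codimension two are dense in $H^1$. A form core is therefore given by compactly supported functions with three properties:

- they vanish near the intersections of collision planes;
- they are smooth off the planes;
- they equal $\xi_{ij}\log(a/r_{ij})$ near each plane, with $\xi_{ij}$ a smooth function on that plane.

On these functions $H$ acts as $-\Delta/2$. Integration by parts gives Eqs. (A.2) and (A.5), with boundary terms $O(r\log^2r)\to0$.

At fixed $N$, choose $R$ so small that $\gamma$ is small. Lemma 1 with $\epsilon=1$, applied on the core, shows that the form norm is equivalent to $\|D\Psi\|+\|\Psi\|$. A change of $R$ alters $A$ by a bounded function, so this equivalence holds for every admissible $R$.

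The completion of the core is $\{\Psi\in L^2:D\Psi\in L^2\}$, where $D\Psi=F\nabla(\Psi/F)$. Indeed, $F^2$ is a Muckenhoupt weight, so states with smooth $\Psi/F$ are dense in this space [15]. Such states can be cut off near the intersections, which have codimension four. Near a single plane they differ from the required form by $O(r\log r)$, which can also be cut off at vanishing cost. All the identities above extend by continuity.

Equation (A.2) gives the IMS localization formula, the continuity equation and the identity in Eq. (4.4) in the usual way. Symmetrizing $|\Psi|^2$ does not raise $q$, so the bosonic ground energy is also the infimum without symmetry.

For the virial identity, differentiate in time the overlap of $\Psi(t)$ with its dilation by $\lambda$, and use Eq. (2.3). Then integrate in time and differentiate at $\lambda=1$. This is legitimate because dilations act continuously on the form domain, $X\cdot A$ is bounded, and $\langle Y\rangle$ stays finite by the continuity equation.

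## Appendix B: Coarse Grained Energy Bounds

From now on $R=N^{-1/10}$. Applying Appendix A to $H_{\theta N}$ and using Eq. (1.2), we find

$$
\gamma\to\gamma_\theta=\frac{4\pi}{b-\theta},\qquad \gamma_0=\frac{a_*}2 .
$$

Define $u=\sqrt{\rho_X+R}-\sqrt R$. Then $u^2\le\rho_X$ and $\rho_X^2-u^4\le4\sqrt R\,\rho_X^{3/2}$. Consequently

$$
\|u\|_2\le1,\qquad Z-4\sqrt{RZ}\le\|u\|_4^4\le Z. \tag{B.1}
$$

The sharp Gagliardo–Nirenberg inequality states that $\Gamma:=\|\nabla u\|_2^2-\gamma_0\|u\|_4^4\ge0$ when $\|u\|_2\le1$. We also use its compactness statement [16]. If $u_n\ge0$, $\|u_n\|_2\le1$, $\gamma_0\|u_n\|_4^4\to\lambda^{-2}\in(0,\infty)$ and $\Gamma(u_n)\to0$, then translates of $u_n$ converge to $\sqrt{\sigma_\lambda}$ in $H^1$.

**Lemma 2.** *(a) There is $\theta_0>0$ such that $N^{-1}H+\theta_0\mathcal C\ge Z-o(1)$.*

*(b) Fix $M$ and $|\theta|\le b/3$. On states supported in $\{Z\le M\}$,*

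$$
N^{-1}H-\theta\,\mathcal C\ \ge\ \tfrac13\Gamma-\tfrac12(\gamma_\theta-\gamma_0)Z-o(1). \tag{B.2}
$$

*Proof.* Work under the hypotheses of Lemma 1, with $\epsilon\le1$. Let $\delta$ denote a quantity of the form $C\gamma\sqrt\epsilon+o(1)$. By Eq. (A.3) and Lemma 1,

$$
\frac2Nq\ge(1-\delta)T-(\gamma+\delta)\bar Z. \tag{B.3}
$$

To bound $T$ from below, take $G_i=\omega(x_i)$ with $\omega=\frac12\nabla\eta_R*\log(1+\rho_X/R)$. Jensen's inequality gives $|G|^2\le N\|\nabla u\|_2^2$. Direct differentiation gives

$$
\operatorname{div}G=-2N\|\nabla u\|_2^2+\frac1{2N}\sum_i\int\frac{|\nabla\eta_R(y-x_i)|^2}{\rho_X(y)+R}\,d^2y .
$$

The last term is at most $CR^{-5}=o(N)$. Put $I=\langle\|\nabla u\|_2^2\rangle$. Expanding $\|(D-G)\Psi\|^2\ge0$ with Eq. (A.5) yields

$$
T\ge I-\frac2N\langle G\cdot A\rangle-o(1).
$$

Split $A=A^>+A^<$ according to whether $r_{ij}\ge r_0=N^{-1/4}$. By Eq. (A.6) and Lemma 1,

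$$
\frac1N\langle|A^>|^2\rangle\le\frac{Cg^2}N\Big(\frac{N^2}{r_0^2}+\sum_iS_i\Big)\le C\gamma^2\big[N^{-1/2}+\epsilon(T+\bar Z)\big].
$$

For $A^<$, use the antisymmetry of $\kappa$ and the bound $|\nabla\omega|\le CR^{-2}\log N$. If $n_i'$ counts the other particles within $r_0$ of $x_i$, then

$$
|G\cdot A^<|=\Big|\sum_{i<j,\ r_{ij}<r_0}\kappa_{ij}\cdot\big(\omega(x_i)-\omega(x_j)\big)\Big|\le CgR^{-2}\log N\sum_in_i' .
$$

Since $n'\le1+\sqrt{n'(n'-1)}$, Eq. (A.6) gives $\sum_i\langle n_i'\rangle\le N+Cr_0(N\sum_iS_i)^{1/2}$. Because $r_0R^{-2}\log N\to0$, this part contributes $o(N)(1+T+\bar Z)$.

Altogether, $T\ge I-\delta(I+T+\bar Z)-o(1)$. With Eq. (B.3), for small $\delta$,

$$
\frac2Nq\ge(1-3\delta)I-(\gamma+2\delta)\bar Z-o(1).
$$

By Eq. (B.1), $I=\langle\Gamma\rangle+\gamma_0\bar Z+o(1)(1+\bar Z)$.

For (a), take $\epsilon=1$ and $\theta=-\theta_0$, with $\theta_0$ so large that $\gamma$ and $\delta$ are small. The claim follows because $\gamma_0>2$. For (b), Eq. (A.4) allows $\epsilon=CR\sqrt M$, so $\delta\to0$. ∎

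Put $z=\gamma_0Z$ and $\lambda_X=z^{-1/2}$. Let $e_X$ be the minimum over $c\in\mathbb R^2$ of $\|\rho_X-\sigma_{\lambda_X}(\cdot-c)\|_1$, attained at $c_X$. We have $|\nabla z|^2\le CN^{-1}R^{-6}\to0$, so localization in $z$ costs $o(1)$ in the total energy.

**Lemma 3.** *For any sequence of normalized bosonic states with $\langle H\rangle\le C$:*

*(i) $\langle z\rangle\le C'$ and $\|\nabla\rho\|_1\le C'N$.*

*(ii) For each $\delta>0$, the probability that $z\ge\delta$ and $e_X\ge\delta$ tends to zero.*

*(iii) For each $\ell$ and $M$, $\langle H_\ell\rangle\ge\langle\min(U_\ell(\lambda_X),M)\rangle-o(1)$.*

*Proof.* The contact is bounded, so Lemma 2(a) bounds $\langle z\rangle$. In the representation of $H_{-\theta_0N}$, Eq. (B.3) then bounds $T$. Hence $\|\nabla\rho\|_1/N\le2\sqrt T+CgP/N$ is bounded. This proves (i).

Take a finite smooth partition $\sum_k\chi_k(z)^2=1$. Let all pieces but the last have supports of small width, and let the last be supported in $z\ge M'$. Write $\langle\cdot\rangle_k$ for unnormalized expectations in $\chi_k\Psi$. By the IMS formula and $H\ge-\beta$, each $\langle H\rangle_k$ is bounded.

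On the bounded pieces, Eq. (B.2) at $\theta=0$ gives $\langle\Gamma\rangle_k\to0$. The last piece has probability at most $C'/M'$. The compactness statement, together with $\|\rho_X-u^2\|_1=1-\|u\|_2^2$, proves (ii).

On the bounded pieces, Eq. (B.2) also gives $\theta\langle\mathcal C\rangle_k\le\frac12(\gamma_\theta-\gamma_0)\langle Z\rangle_k+o(1)$. Let $N\to\infty$, and then let $\theta\to0$ from both sides. We obtain

$$
\langle\mathcal C\rangle_k=\frac{2\pi}{b^2}\langle Z\rangle_k+o(1)=\beta\langle z\rangle_k+o(1).
$$

Let $z_k$ be the upper end of the support of $\chi_k$. Equation (2.2), used at the parameter $\log z_k$, gives

$$
\langle H_\ell\rangle_k\ge\beta\big\langle-z_k+(\log z_k-\ell)z\big\rangle_k-o(1)\ge\big\langle U_\ell(\lambda_X)-\beta(z_k-z)\big\rangle_k-o(1).
$$

On the last piece use $H_\ell\ge\mathcal C-\beta e^{\ell+1}$ and Lemma 2(a). For large $M'$ they give $\langle H_\ell\rangle_k\ge\langle M\rangle_k-o(1)$. Summing the pieces and letting the width tend to zero proves (iii). ∎

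Suppose now that $\langle Y\rangle$ is bounded as well. Half the mass of $\rho_X$ lies in the disc $|x|^2\le2(Y+R^2)$, so $Z\ge1/[8\pi(Y+R^2)]$. Thus $\lambda_X$ is tight in $(0,\infty)$, $e_X\to0$ in probability, and $c_X$ is tight. We claim that, with errors tending to zero in probability,

$$
Y\ge m_2\lambda_X^2+|c_X|^2-o(1),\qquad d^2=Y+m_2-2m_2\lambda_X+o(1). \tag{B.4}
$$

The first statement is Fatou's lemma. For the second, write $d^2=Y+m_2-2\mathcal M(\mu_X)$, where $\mathcal M(\mu)$ is the supremum of $\int x\cdot y$ over couplings of $\mu$ and $\sigma$. On measures with bounded second moment, gluing couplings gives, for every $r$,

$$
|\mathcal M(\mu)-\mathcal M(\mu')|\le r\,W_1(\mu,\mu')+C\Big(\int_{|y|>r}|y|^2\sigma\Big)^{1/2}.
$$

So $\mathcal M$ is weakly continuous on such measures. The Cauchy–Schwarz inequality gives $\mathcal M(\sigma_\lambda(\cdot-c))=m_2\lambda$, and the claim follows.

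*Proof of the Proposition.* Since $K_\ell$ is affine in $\ell$, it suffices to treat $\ell=\pm\ell_0$. Take $\Lambda>4\beta\ell_0/m_2$, and consider any sequence of states with $\langle K_\ell+\Lambda d^2\rangle\le0$. By Eq. (2.2) and $Y\le2m_2+2d^2$, both $\langle Y\rangle$ and $\langle H\rangle$ are bounded.

Fix $M>U_\ell(1)$. Lemma 3(iii) bounds $\langle K_\ell+\Lambda d^2\rangle$ from below, up to $o(1)$, by the mean of

$$
\min(U_\ell(\lambda_X),M)-U_\ell(1)-\beta\ell(Y/m_2-1)+\Lambda d^2 .
$$

This random variable is bounded below by a constant. By Eq. (B.4), up to $o(1)$ in probability it equals

$$
\Big[\min(U_\ell(\lambda),M)-U_\ell(1)-\beta\ell(\lambda^2-1)+\Lambda m_2(\lambda-1)^2\Big]+\Big(\Lambda-\frac{\beta\ell}{m_2}\Big)(Y-m_2\lambda^2),
$$

with $\lambda=\lambda_X$. The sum of the first three terms in the bracket vanishes to second order at $\lambda=1$, and it is at least $-C(1+\lambda^2)$. The bracket is therefore nonnegative for all $\lambda>0$ once $\Lambda$ is large, independently of the states. The last term is at least $-o(1)$ in probability. Hence $\liminf\langle K_\ell+\Lambda d^2\rangle\ge0$, which is Eq. (4.2). ∎

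## Appendix C: Preparation of the Initial State

Lemma 3 does not exclude a few distant atoms that carry a finite share of $Y$. To exclude them we estimate the energy of a single particle.

Keep $R$ and $g$ as for $H$ with $N$ particles. Consider a system of $N$ or $N+1$ particles, and single out one of them, with index $0$ and position $x$. Let $X$ denote the others. Primes on $q$ and $D$ refer to the system without particle $0$.

**Lemma 4.** *Let $\Psi(x,X)\ge0$ be normalized. Suppose that $Z\le C$ and $\|\rho_X-\sigma\|_1=o(1)$ uniformly on its support. With $\Theta(X)=\|\Psi(\cdot,X)\|_2$,*

$$
q[\Psi]\ge q'[\Theta]+\tfrac12\|D_0\Psi\|^2-\gamma_0\langle\sigma(x)\rangle-o(1)\big(1+T+\|D_0\Psi\|^2\big). \tag{C.1}
$$

*If $\Psi/F$ is a function of $x$ times a function of $X$, equality holds up to an error of the same form.*

*Proof.* By Eq. (A.4), any disc of radius $4R$ contains at most $n=CNR$ particles. Put $F_0(x)=\prod_jf(x-x_j)$. For fixed $p\ge1$, the arithmetic–geometric mean inequality and Eq. (A.1) give

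$$
\int(F_0^p-1)\,d^2x\le\frac1n\sum_j\int\big(f(x-x_j)^{pn}-1\big)\,d^2x\le C_pR^2. \tag{C.2}
$$

So $F_0-1\to0$ in every $L^p$ with $p<\infty$. At fixed $X$ define $\Xi^2=\int(\Psi^2+|D_0\Psi|^2)\,d^2x$. Since $F_0\ge1$, we have $\|\Psi/F_0\|_{H^1}\le\Xi$. The Sobolev and Hölder inequalities then give

$$
\|\Psi(\cdot,X)\|_6\le C\,\Xi. \tag{C.3}
$$

The terms of $V_2$ that contain particle $0$ form a potential between $\gamma\,\eta_R*\rho_X/F_0$ and $\gamma\,\eta_R*\rho_X$. It converges to $\gamma_0\sigma$ in $L^{3/2}$. By Eq. (C.3), we may replace it by $\gamma_0\sigma$ within the stated error.

The terms of $V_3$ that contain particle $0$ contribute at most $Cg^2S_0$. As a function of $x$, $(n_0-1)/(NR^2)$ is bounded in $L^1\cap L^2$. Equation (A.7) with $\epsilon=CR$, together with Eq. (C.3), shows that these terms also lie within the error.

It remains to compare the kinetic energies of the other particles. We have

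$$
\Theta\,D_j'\Theta=\int\Psi\,D_j\Psi\,d^2x+\int\kappa(x_j-x)\,\Psi^2\,d^2x. \tag{C.4}
$$

The last integral is at most $gJ_j/2\pi$ in modulus, where

$$
J_j=\int_{|x-x_j|<2R}\frac{\Psi^2}{|x-x_j|}\,d^2x .
$$

Let $\alpha_j$ and $\alpha_j'$ be the $L^2$ norms of $\Psi$ and $D_0\Psi$ on this disc. The first vector field of Lemma 1, used in the variable $x$ alone and centered at $x_j$, gives

$$
J_j\le\frac{\alpha_j^2}R+2\alpha_j\alpha_j'+\frac g\pi\sum_{k:\ r_{jk}<3R}J_k .
$$

The last term is a linear map of the vector $(J_k)$ with $\ell^2$ norm at most $gn\to0$, so it can be absorbed. We also have

$$
\alpha_j^2\le\min(\Theta^2,CR^{4/3}\Xi^2),\qquad \sum_j\alpha_j^2\le n\Theta^2,\qquad \sum_j\alpha_j'^2\le n\Xi^2 .
$$

Hence $\sum_jJ_j^2\le CNR^{1/3}\Theta^2\Xi^2$.

Divide Eq. (C.4) by $\Theta$ and apply the Cauchy–Schwarz inequality to its first integral. Writing $D_X=(D_j)_{j\ne0}$, we find

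$$
\|D'\Theta\|\le\|D_X\Psi\|+o(N^{-1/2})\big(1+\|D_0\Psi\|\big).
$$

Squaring proves Eq. (C.1). In the product case $D_j\Psi/\Psi$ is independent of $x$, so the Cauchy–Schwarz step is an equality. ∎

**Lemma 5.** *There are normalized bosonic states with $\langle H\rangle\to-\beta$ and $\langle Y\rangle\to m_2$.*

*Proof. Step 1: fixing the center.* Start from any states $\Psi$ with $\langle H\rangle\to-\beta$. The function $U$ attains $-\beta$ only at $\lambda=1$. Lemma 3 therefore gives $z\to1$ and $e_X\to0$ in probability.

For small fixed $\delta$ and $c\in\mathbb R^2$, set

$$
\chi_c(X)=\big(\delta-\|\rho_X-\sigma(\cdot-c)\|_1-|z-1|\big)_+ .
$$

For each $X$, the set of $c$ with $\chi_c\ne0$ has bounded area. Thus $\int\chi_c^2\,d^2c\le1/2$ and $\int|\nabla\chi_c|^2\,d^2c=o(1)$. Complete the family to a partition of unity with one further function. The IMS formula and $H+\beta\ge0$ give

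$$
\int\big(q[\chi_c\Psi]+\beta\|\chi_c\Psi\|^2\big)\,d^2c=o(1).
$$

On the other hand, $\int\|\chi_c\Psi\|^2\,d^2c$ stays bounded away from zero. So some normalized $\chi_c\Psi$ has energy $-\beta+o(1)$.

Translate this state to $c=0$, let $\delta=\delta_N\to0$ slowly, and cut it off outside a sufficiently large ball. The result is supported in a compact set $\Omega_N$ on which $\|\rho_X-\sigma\|_1+|z-1|\le\delta_N$.

Let $\Psi_*\ge0$ be a symmetric minimizer of $q$ among normalized states supported in $\Omega_N$. It exists by Rellich's theorem, since $F\ge1$ and $F\in L^p_{\rm loc}$ for all finite $p$. Its energy $E_*$ tends to $-\beta$.

*Step 2: adding a particle.* Apply the equality case of Lemma 4 to

$$
\Psi(x,X)=\Psi_*(X)\,\frac{\sqrt{\sigma(x)}\,F_0(x)}{(\int\sigma F_0^2)^{1/2}} .
$$

By Eq. (C.2), $\|D_0\Psi\|^2\to1$ and $\gamma_0\langle\sigma(x)\rangle\to1$. The quantity $T$ is bounded, by Eq. (B.3) for $\Psi_*$ and the kinetic comparison above. Hence $B_{N+1}\ge\beta+\frac12-o(1)$, that is,

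$$
\liminf_{N\to\infty}B_{N+1}/B_N\ge1+b>3 .
$$

In particular, $B_{N-1}\le\beta/3$ for large $N$.

*Step 3: decay.* This is an Agmon-type argument [17]. Choose $r_1$ so that $\gamma_0\sigma\le\beta/6$ for $|x|\ge r_1$. Let $\chi(x_1)\ge0$ be locally Lipschitz and supported in that region. The Euler–Lagrange equation for $\Psi_*$ gives

$$
\frac{q[\chi\Psi_*]}{\|\chi\Psi_*\|^2}=E_*+\frac{\langle|\nabla\chi|^2\rangle}{2\langle\chi^2\rangle}.
$$

If $\langle|\nabla\chi|^2\rangle\le\langle\chi^2\rangle$, then Eq. (B.3) bounds $T$ for the normalized state $\chi\Psi_*$. Lemma 4 then shows that the left side is at least $-\beta/3-\beta/6-o(1)$. In either case, for large $N$,

$$
\langle\chi^2\rangle\le\frac2\beta\langle|\nabla\chi|^2\rangle .
$$

Take $\chi=(|x_1|-r_1)_+$, and then its square. This gives $\langle|x_1|^4\rangle\le C$. The one-body distribution converges weakly to $\sigma$, so $\langle Y\rangle\to m_2$. ∎

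*Proof of Theorem 2.* The function $U_\ell(\lambda)+\frac12m_2w_0\lambda^2$ has its unique minimum, $E_0$, at the root $\lambda_0$ of Eq. (2.8). Dilating the states of Lemma 5 by $\lambda_0$ shows that the ground energy is at most $E_0+o(1)$.

The states in the theorem therefore have bounded $\langle H\rangle$ and $\langle Y\rangle$. For fixed $M>E_0$, Lemma 3(iii) gives

$$
\Big\langle\min(U_\ell(\lambda_X),M)+\frac{w_0}2Y-E_0\Big\rangle\le o(1).
$$

The random variable here is bounded below, and by Eq. (B.4) its negative part tends to zero in probability. It therefore tends to zero in mean. Using Eq. (B.4) again, $\lambda_X\to\lambda_0$ and $c_X\to0$ in probability, and $Y\to m_2\lambda_0^2$ in mean.

Weak convergence together with convergence of second moments gives $\langle W_2^2(\mu_X,\sigma_{\lambda_0})\rangle\to0$. We also obtain $\langle H_\ell\rangle\to U_\ell(\lambda_0)$.

After rescaling to unit size, these limits say that $\langle\mathcal G_{\ell+\log\lambda_0^2}\rangle\to0$. Equation (4.3) then gives $\langle\mathcal C\rangle\to\beta/\lambda_0^2$ in the original state. Hence $\langle H\rangle=\langle H_\ell\rangle+\ell\langle\mathcal C\rangle\to U(\lambda_0)$, which completes Eq. (2.5). ∎

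## References

[1] L. P. Pitaevskii and A. Rosch, Phys. Rev. A **55**, R853 (1997).

[2] C.-A. Chen and C.-L. Hung, Phys. Rev. Lett. **125**, 250401 (2020); B. Bakkali-Hassani et al., Phys. Rev. Lett. **127**, 023603 (2021).

[3] M. Olshanii, H. Perrin, and V. Lorent, Phys. Rev. Lett. **105**, 095302 (2010); J. Hofmann, Phys. Rev. Lett. **108**, 185303 (2012).

[4] R. L. Frank and R. Seiringer, arXiv:2611.06669, Theorem 1 and Sec. 2.

[5] S. G. Rajeev, arXiv:hep-th/9905120; H.-W. Hammer and D. T. Son, Phys. Rev. Lett. **93**, 250408 (2004).

[6] J. Maki, S.-J. Jiang, and F. Zhou, arXiv:1606.05654.

[7] J. Maki, M. Mohammadi, and F. Zhou, Phys. Rev. A **90**, 063609 (2014).

[8] D. S. Petrov, SciPost Phys. **19**, 037 (2025); arXiv:2412.17078.

[9] M. Suchorowski, F. Brauneis, H.-W. Hammer, M. Tomza, and A. G. Volosniev, Phys. Rev. Lett. **136**, 243402 (2026).

[10] L. Boßmann, C. Dietze, and P. T. Nam, arXiv:2307.00956; L. Reichmann, arXiv:2610.33212.

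[11] G. F. Dell'Antonio, R. Figari, and A. Teta, Ann. Inst. Henri Poincaré **60**, 253 (1994).

[12] Y. Brenier, Commun. Partial Differ. Equ. **25**, 737 (2000); F. Golse and T. Paul, arXiv:1912.06750. Transport distances in mean-field dynamics go back to R. L. Dobrushin, Funct. Anal. Appl. **13**, 115 (1979).

[13] R. Jastrow, Phys. Rev. **98**, 1479 (1955). For point interactions as weighted energy forms, see S. Albeverio, R. Høegh-Krohn, and L. Streit, J. Math. Phys. **18**, 907 (1977).

[14] M. Hoffmann-Ostenhof, T. Hoffmann-Ostenhof, A. Laptev, and J. Tidblom, arXiv:math/0608299; D. Lundholm, arXiv:1101.2653.

[15] T. Kilpeläinen, Ann. Acad. Sci. Fenn. Ser. A I Math. **19**, 95 (1994).

[16] M. I. Weinstein, Commun. Math. Phys. **87**, 567 (1983), and Commun. Partial Differ. Equ. **11**, 545 (1986); M. K. Kwong, Arch. Ration. Mech. Anal. **105**, 243 (1989).

[17] S. Agmon, *Lectures on Exponential Decay of Solutions of Second-Order Elliptic Equations* (Princeton University Press, 1982).
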